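\documentclass[11pt]{article}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{\textbf{Stable tubes occur in one-parameter families}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every stable tube of a finite-dimensional algebra over an algebraically closed field, tame or wild, belongs to a family of tubes parametrized by a smooth algebraic curve, all other members of which are homogeneous. Hence an algebra has either no stable tube, or as many as the field has elements. We also show that the curve is special: the identity of its Jacobian is the sum of an endomorphism and its Rosati conjugate.
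\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a finite-dimensional algebra over an algebraically closed field $k$, and let $\tau$ be its Auslander--Reiten translation. A \emph{stable tube of rank $r$} is a connected component of the Auslander--Reiten quiver of $A$ of the form $\mathbb{Z}A_{\infty}/(\tau^{r})$. It is \emph{homogeneous} if $r=1$. By \cite{hpr}, the stable tubes are the components which contain a $\tau$-periodic module and no projective or injective module.

In the classical situations tubes come in families. For a tame algebra, Crawley-Boevey showed that almost all indecomposable modules of a given dimension lie in homogeneous tubes, and that these tubes are parametrized by rational curves \cite{cb1,cb2}. Families of tubes are also known for canonical and concealed-canonical algebras \cite{ri1,lp}, for generalized canonical algebras \cite{sk} and for wild blocks of group algebras \cite{er}. This paper asks whether, over an arbitrary algebra, a stable tube can occur in isolation. As far as we are aware, it was not even known whether an algebra with one stable tube must have a second one, or must have a homogeneous one. We show that the picture familiar from tame algebras holds near every stable tube of every algebra.

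\begin{thm}{(see Thm. \ref{t1})}\label{ti1}
Let $\cT$ be a stable tube of rank $r$, and let $X_{1}\rightarrow X_{2}\rightarrow\cdots$ be a ray of $\cT$ starting on the mouth. There exist a smooth connected affine curve $C=\Spec R$, a point $c\in C$ and an $A\otimes R$-module $M$, free of finite rank over $R$, with the following properties.
\begin{enumerate}
\item For all $n\geq 1$ we have $M/\fm_{c}^{n}M\simeq X_{nr}$.
\item For every point $x\neq c$, the modules $M/\fm_{x}^{n}M$, $n\geq 1$, are the vertices of a homogeneous tube $\cT_{x}$.
\item The tubes $\cT_{x}$ are distinct from each other and from $\cT$.
\end{enumerate}
\end{thm}

Nothing is assumed about the representation type of $A$, the characteristic of $k$ or the endomorphism rings of the modules in $\cT$. The closest earlier results for arbitrary algebras concern the tube itself and its limits. A ray has a Pr\"ufer module as its direct limit (see \cite{ri2}), and Krause proved that a tube gives rise to a generic module \cite{kr}. Deformation rings of modules in homogeneous tubes are studied in \cite{crv}. These results do not produce other tubes.

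For a tame algebra the curve $C$ is rational. Our second result restricts it in general.

\begin{thm}{(see Thm. \ref{t2})}\label{ti2}
Let $\overline{C}$ be the smooth compactification of the curve constructed in Theorem \ref{ti1}. The Jacobian of $\overline{C}$ has an endomorphism $h$ with $h+h^{\dagger}=1$, where $\dagger$ is the Rosati involution. If $\End(X_{r})=k$, then $C$ is rational.
\end{thm}

Here are two direct consequences of Theorem \ref{ti1}. In the second one, $\Omega$ is the syzygy operator.

\begin{cor}{(see Cor. \ref{c1})}\label{ci}
\begin{enumerate}
\item If $A$ has a stable tube, then its set of homogeneous tubes has the cardinality of $k$.
\item Suppose that $A$ is symmetric and has no $\Omega$-periodic simple module. If $A$ has a non-zero $\Omega$-periodic module, of any period, then it has a one-parameter family of pairwise non-isomorphic indecomposable modules $N$ with $\Omega^{2}N\simeq N$.
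\end{enumerate}
\end{cor}

Part $(2)$ applies to commutative Gorenstein local algebras of embedding dimension at least two, where periods larger than two do occur \cite{gp}.

Let us outline the proof. The Pr\"ufer module of the ray gives a formal deformation $\cM$ of $X_{r}$ over $k[[t]]$. This step is known, and the difficulty is that a formal arc in a module variety is usually transcendental. Counting dimensions along the meshes of the tube gives
$$\dim\Hom(X_{mr},X_{nr})=(e-1)mn+\min(m,n),\qquad e=\dim\End(X_{r}).$$
We read this as a statement about the linear equations, over $k[[s,t]]$, which define the homomorphisms between two independent members of $\cM$. Their rank drops by exactly one, and it does so exactly along the diagonal $s=t$ (Prop. \ref{p2}). It follows that the generic fibre of $\cM$ is fixed by $\tau$, even when $r>1$ (Prop. \ref{p4}).

These properties pass to the Zariski closure of the arc. At a general point $N$ of the closure, the rank condition makes every tangent vector an eigenvector for the action of $\End(N)$ on $\Ext^{1}(N,N)$. By the Auslander--Reiten formula such eigenvectors lie on finitely many lines, so the closure is a curve (Prop. \ref{p5}). We then show that the general point of this curve carries a homogeneous tube (Prop. \ref{p6}), and we remove repetitions using Tsen's theorem.

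Two questions are left open. We do not know whether a curve of positive genus actually occurs, and we do not treat tubes which contain projective or injective modules.

\bigskip

\textbf{Conventions and notation:}
Modules over $A$ are finite-dimensional left modules, except for families and Pr\"ufer modules. We write $[X,Y]=\dim_{k}\Hom_{A}(X,Y)$, and $(-)^{*}$ for the $k$-dual. Unadorned tensor products are over $k$, and a field written as a subscript denotes extension of scalars. We set
$$\cO=k[[t]],\qquad K=k((t)),\qquad \Lambda=k[[s,t]].$$
The \emph{nullity} of a matrix over a domain is the dimension of its kernel over the fraction field. Points of varieties are closed points, and a property holds at a \emph{general} point if it holds on a dense open subset. Our reference for Auslander--Reiten theory is \cite{ars}.

\section{Tubes and formal families}

\subsection{Almost split sequences}

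We will use the following standard facts (see \cite[Ch. IV, V]{ars}).

\begin{itemize}
\item[(A1)] Let $X$ be indecomposable, let $X\rightarrow E$ be minimal left almost split, and let $X'$ be the cokernel. The multiplicity of $X$ as a direct summand of a module $Y$ is
$$[X,Y]-[E,Y]+[X',Y].$$
If $X$ is not injective, then $0\rightarrow X\rightarrow E\rightarrow X'\rightarrow 0$ is almost split, and the multiplicity of $X'$ in $Y$ is $[Y,X]-[Y,E]+[Y,X']$.

\item[(A2)] If $E$ is a sum of pairwise non-isomorphic indecomposable modules $E_{j}$, then any choice of irreducible maps $X\rightarrow E_{j}$ defines a minimal left almost split map $X\rightarrow E$.

\item[(A3)] The Nakayama functor $\nu=\Hom(-,A)^{*}$ is right exact, and $\Hom(Y,\nu P)\simeq\Hom(P,Y)^{*}$ for $P$ projective. For a projective presentation $P_{1}\rightarrow P_{0}\rightarrow X\rightarrow 0$ of any module $X$, the kernel of $\nu P_{1}\rightarrow\nu P_{0}$ is the sum of $\tau X$ and an injective module. This injective module is zero if the presentation is minimal.

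\item[(A4)] There is an isomorphism $\Ext^{1}(Y,\tau X)\simeq\underline{\Hom}(X,Y)^{*}$, natural in $Y$. Here $\underline{\Hom}$ denotes homomorphisms modulo those which factor through a projective module.

\item[(A5)] Let $X$ be indecomposable. A non-split exact sequence $0\rightarrow\tau X\rightarrow E\rightarrow X\rightarrow 0$ is almost split if every element of $\rad\End(X)$ factors through $E\rightarrow X$.
\end{itemize}

For a field extension $F$ of $k$ we have $\rad(A_{F})=(\rad A)_{F}$, and the projective and injective $A_{F}$-modules are extended from $k$. In particular minimal projective presentations, and hence $\tau$, commute with extensions of such fields.

\subsection{Families of modules}

\begin{df}\label{d1}
\begin{enumerate}
\item A \emph{family} over a commutative $k$-algebra $R$ is an $A\otimes R$-module $M$ which is free of finite rank over $R$. Its fibre at a point $x$ is denoted by $M(x)$.
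\item A \emph{formal family} is a family $\cM$ over $\cO$. We write $\cM_{n}$ for the $A$-module $\cM/t^{n}\cM$.
\item A \emph{model} of a formal family $\cM$ is a family $M$ over a smooth connected affine curve $C$, with a point $c$ and an isomorphism $\widehat{\cO}_{C,c}\simeq\cO$ under which the completion of $M$ at $c$ is isomorphic to $\cM$.
\end{enumerate}
\end{df}

After choosing a basis, a family of rank $d$ is an algebra map $\rho:A\rightarrow\Mat_{d}(R)$. To a formal family we attach the following map of free $\Lambda$-modules:
$$D=D(s,t):\Mat_{d}(\Lambda)\longrightarrow\Hom_{k}(A,\Mat_{d}(\Lambda)),\qquad D(G)=\rho(t)G-G\rho(s).$$
For a family $M$ over $R$ the same formula defines a matrix $D$ over $R\otimes R$. Its nullity at $(x,y)$ is $[M(x),M(y)]$. Its image at $(x,x)$ is the space of inner derivations $A\rightarrow\End_{k}(M(x))$, and $\Ext^{1}(M(x),M(x))$ is the space of all derivations modulo inner ones. For a formal family, the derivation $\rho'(0)$ represents the extension
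\begin{equation}\label{e1}
0\longrightarrow\cM_{1}\longrightarrow\cM_{2}\longrightarrow\cM_{1}\longrightarrow 0.
\end{equation}

A matrix $G\in\Mat_{d}(\Lambda/(s^{m},t^{n}))$ defines a $k$-linear map
$$G^{\flat}:\cM_{m}\longrightarrow\cM_{n},\qquad v\longmapsto\text{coefficient of }s^{m-1}\text{ in }G(s,t)v(s).$$
Every $k$-linear map is of this form for a unique $G$, and it is $A$-linear if and only if $D(G)=0$. Thus
\begin{equation}\label{e2}
\Hom(\cM_{m},\cM_{n})\simeq\ker\big(D\bmod(s^{m},t^{n})\big).
\end{equation}
There is a similar description in one variable when $\cM_{m}$ or $\cM_{n}$ is replaced by a fixed module $Y$. The Smith normal form over $\cO$ then gives
\begin{equation}\label{e3}
\dim_{K}\Hom(Y_{K},\cM_{K})=\lim_{n}\frac{[Y,\cM_{n}]}{n},\qquad
\dim_{K}\Hom(\cM_{K},Y_{K})=\lim_{n}\frac{[\cM_{n},Y]}{n},
\end{equation}
where homomorphisms are taken over $A_{K}$. We denote the first of these numbers by $h_{\cM}(Y)$.

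\begin{df}\label{d2}
A formal family $\cM$ has \emph{no constant part} if, for every indecomposable module $X$, with the notation of \emph{(A1)},
$$h_{\cM}(X)-h_{\cM}(E)+h_{\cM}(X')=0.$$
\end{df}

\begin{lem}\label{l1}
\begin{enumerate}
\item If all the $\cM_{n}$ are indecomposable, then $\cM$ has no constant part.
\item Suppose that $\cM$ has no constant part, and let $X$ be indecomposable. Then $X_{K}$ is not a direct summand of $\cM_{K}$. Moreover, every composite of $A\otimes\cO$-linear maps $X\otimes\cO\rightarrow\cM\rightarrow X\otimes\cO$ lies in $\rad\End(X)\otimes\cO$.
\end{enumerate}
\end{lem}

\textit{Proof:} $(1)$ By (A1) and (\ref{e3}), the number in Definition \ref{d2} is the limit of $\mu_{n}/n$, where $\mu_{n}\leq 1$ is the multiplicity of $X$ in $\cM_{n}$.

$(2)$ The same number is the dimension of the cokernel of $\Hom(E_{K},\cM_{K})\rightarrow\Hom(X_{K},\cM_{K})$. A split monomorphism $X_{K}\rightarrow\cM_{K}$ would therefore factor through $E_{K}$. Then $X\rightarrow E$ would split over $K$, hence over $k$, which is false. Finally, an element of $\End(X)\otimes\cO$ outside $\rad\End(X)\otimes\cO$ is invertible in the local algebra $\End(X)\otimes K$, so it cannot factor through $\cM$. \hfill $\Box$

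\begin{rmk}\label{r1}
\emph{Let $M$ be a family over a smooth connected affine curve $\Spec R$, and let $\cM$ be its completion at a point $x$. The maps $R\rightarrow\cO$ and $R\otimes R\rightarrow\Lambda$ are injective. So the numbers $h_{\cM}(Y)$, and the nullities of $D(s,t)$ and $D(t,t)$, do not depend on $x$.}
\end{rmk}

\subsection{The formal family of a stable tube}

From now on we fix a stable tube $\cT$ of rank $r$. We label its vertices $X(a,b)$, for integers $a<b$, the only identifications being $X(a+r,b+r)=X(a,b)$. We put $X(a,a)=0$. The labels are chosen so that the almost split sequences have the form
\begin{equation}\label{e4}
0\longrightarrow X(a,b)\longrightarrow X(a,b+1)\oplus X(a+1,b)\longrightarrow X(a+1,b+1)\longrightarrow 0,
\end{equation}
and so that the ray of Theorem \ref{ti1} is $X_{b}=X(0,b)$. The next proposition is a version of the usual construction of Pr\"ufer and adic modules (see \cite{kr,ri2}). We include a proof because we need two rays at once.

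\begin{prop}\label{p1}
There are formal families $\cM$ and $\cM'$ such that
$$\cM_{n}\simeq X(0,nr),\qquad\cM'_{n}\simeq\tau X(0,nr),\qquad\cM_{K}\simeq\cM'_{K}.$$
\end{prop}

\textit{Proof:} We first choose irreducible maps
$$i:X(a,b)\rightarrow X(a,b+1),\qquad p:X(a,b)\rightarrow X(a+1,b)$$
for $a\geq 0$, maps to or from $0$ being zero. Choose the maps $i$ for $a=0$ arbitrarily, and proceed by induction on $a$ and then on $b$. Once $i$ and $p$ are defined on $X(a,b)$, the map $(i,p)$ is minimal left almost split by (A2). Writing its cokernel as $(p,-i)$ defines the two maps which end in $X(a+1,b+1)$.

The resulting squares are cartesian and cocartesian. Starting from the mouth, we see that the maps $i$ are injective and the maps $p$ are surjective. Let $U_{a}$ be the union of the $X(a,b)$ over all $b$. We obtain surjections $p:U_{a}\rightarrow U_{a+1}$ such that $p^{-1}(X(a+1,b))=X(a,b)$ for $b>a$.

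We claim that a map $f:X(a,b)\rightarrow Y$ factors through $i$ if $Y$ is indecomposable and not isomorphic to any $X(a',b)$ with $a\leq a'<b$. Indeed $f=f_{1}i+f_{2}p$, because $(i,p)$ is left almost split. By descending induction on $a$ we have $f_{2}=gi$, and so $f=(f_{1}+gp)i$.

In particular, every irreducible map $X(0,b)\rightarrow X(r,r+b+1)$ has the form $ui$. The map $u$ is an isomorphism, since $i$ does not split. By induction on $b$ we get an isomorphism $u:U_{0}\rightarrow U_{r}$ which carries $X(0,b)$ onto $X(r,r+b)$ for all $b$.

Set $\alpha=p^{r-1}:U_{0}\rightarrow U_{r-1}$ and $\beta=u^{-1}p:U_{r-1}\rightarrow U_{0}$. Let $t$ act on $U_{0}$ by $\beta\alpha$ and on $U_{r-1}$ by $\alpha\beta$. Both actions are surjective. The kernel of $t^{n}$ is $X(0,nr)$ on $U_{0}$, and it is $X(r-1,r-1+nr)=\tau X(0,nr)$ on $U_{r-1}$. Let $\cM$ and $\cM'$ be the inverse limits of these kernels along $t$. They are free of finite rank over $\cO$ and have the required truncations. The maps $\alpha$ and $\beta$ induce maps between them whose composites are multiplication by $t$, so $\cM_{K}\simeq\cM'_{K}$. \hfill $\Box$

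\begin{lem}\label{l2}
Fix $a_{0}\in\mathbb{Z}$, and set $N_{n}=X(a_{0},a_{0}+nr)$ and $e=[N_{1},N_{1}]$. Then
$$[N_{m},N_{n}]=(e-1)mn+\min(m,n),\qquad[N_{n},A]=n[N_{1},A].$$
\end{lem}

\textit{Proof:} We may assume $a_{0}=0$. Let $n\geq 1$, and add the second formula of (A1) over the sequences (\ref{e4}) with $0\leq a<r$ and $nr\leq b<(n+1)r$. The sum telescopes to
$$2[Y,N_{n}]-[Y,N_{n-1}]-[Y,N_{n+1}].$$
The module $N_{m}$ occurs among the right-hand terms of these sequences once if $m=n$, and never otherwise. So for $Y=N_{m}$ the sum is $\delta_{mn}$. The function $n\mapsto\min(m,n)$ satisfies the same relation, and both functions vanish at $n=0$. Hence $[N_{m},N_{n}]-\min(m,n)$ is linear in $n$.

Using the left-hand terms and the first formula of (A1), we find that it is also linear in $m$. This proves the first equality. The second follows in the same way, because no left-hand term is projective. \hfill $\Box$

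\section{Thin families}

In this section we turn Lemma \ref{l2} into conditions on generic fibres, which can then be transported along a Zariski closure.

\subsection{Characterization of thin families}

\begin{df}\label{d3}
Let $\cM$ be a formal family and let $e=[\cM_{1},\cM_{1}]$. We call $\cM$ \emph{thin} if the following conditions hold.
\begin{enumerate}
\item The extension \emph{(\ref{e1})} does not split.
\item The matrix $D(s,t)$ has nullity $e-1$.
\item The matrix $D(t,t)$ has nullity $e$, that is, $\dim_{K}\End(\cM_{K})=e$.
\end{enumerate}
\end{df}

\begin{prop}\label{p2}
Suppose that \emph{(\ref{e1})} does not split. Then $\cM$ is thin if and only if
\begin{equation}\label{e5}
[\cM_{m},\cM_{n}]=(e-1)mn+\min(m,n)\qquad\text{for all }m,n.
\end{equation}
In this case $\Mat_{d}(\Lambda)$ has a basis $1,v_{2},\dots,v_{e},w_{1},\dots,w_{d^{2}-e}$ such that
$$D(1)=(t-s)\xi,\qquad D(v_{j})=0,$$
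where $\xi$ and the $D(w_{j})$ form part of a basis of the target of $D$.
\end{prop}

\textit{Proof:} For a finitely generated $\Lambda$-module $Q$ we have
$$\dim_{k}Q/(s^{n},t^{n})Q=n^{2}\operatorname{rank}Q+O(n).$$
This is clear for free modules and for torsion modules, and the general case follows by comparing $Q$ with a free module. Apply it to the cokernel of $D$. By (\ref{e2}), the nullity of $D$ is $\lim[\cM_{n},\cM_{n}]/n^{2}$. Thus (\ref{e5}) implies condition $(2)$ of Definition \ref{d3}, and we may assume this condition from now on.

Choose a basis $1,v_{2},\dots,v_{e}$ of $\End(\cM_{1})$, and complete it by elements $w_{j}$ to a basis of $\Mat_{d}(k)$. We have $D(1)=\rho(t)-\rho(s)=(t-s)\xi$, and $\xi(0,0)=\rho'(0)$ is not an inner derivation. So $\xi$ and the $D(w_{j})$ are linearly independent modulo $(s,t)$. They span a direct summand of rank $d^{2}-e+1$, which is the rank of $D$. This summand therefore contains the image of $D$.

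After subtracting from each $v_{j}$ a $\Lambda$-linear combination of $1$ and the $w_{l}$, we get $D(v_{j})=g_{j}(t)\xi$ with $g_{j}\in k[[t]]$. Let $a\leq\infty$ be the smallest order of vanishing of the $g_{j}$, with $a=\infty$ if $e=1$. Condition $(3)$ holds if and only if $a=\infty$. On the other hand, the cokernel of $D$ is the sum of a free module and $\Lambda/(t-s,t^{a})$. Hence (\ref{e2}) gives
$$[\cM_{m},\cM_{n}]=(e-1)mn+\min(m,n,a),$$
and (\ref{e5}) is also equivalent to $a=\infty$. \hfill $\Box$

\subsection{Indecomposability of the truncations}

For thin families the first part of Lemma \ref{l1} has a converse.

\begin{prop}\label{p3}
If $\cM$ is thin and has no constant part, then every $\cM_{n}$ is indecomposable. Moreover, the image of $\ker D$ in $\End(\cM_{1})$ is the radical.
\end{prop}

\textit{Proof:} Let $E=\End(\cM_{n})$, and let $J\subset E$ be the set of maps $G^{\flat}$ with $G\in\ker D\subset\Mat_{d}(\Lambda)$. By (\ref{e2}) and Proposition \ref{p2}, $E$ is the direct sum of $J$ and the maps $G^{\flat}$ where $G$ is a scalar matrix killed by $t-s$ modulo $(s^{n},t^{n})$. The latter are the multiplications by elements of $k[t]/(t^{n})$. So
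$$E=k[t]/(t^{n})\oplus J,\qquad tJ\subset J,\qquad Jt\subset J.$$

Let us show that $J\cdot J\subset\rad E$. Take $G,H\in\ker D$, an indecomposable module $X$, and maps $\alpha:X\rightarrow\cM_{n}$ and $\beta:\cM_{n}\rightarrow X$. We must check that $\beta H^{\flat}G^{\flat}\alpha$ is not invertible.

If we do not reduce modulo $t^{n}$ in the formula for $G^{\flat}$, we obtain an $A$-linear lift $\cM_{n}\rightarrow\cM$ of $G^{\flat}$. Compose it with $\alpha$ and extend $\cO$-linearly, to get $\iota:X\otimes\cO\rightarrow\cM$. Next, view $\cM$ as a family over $k[[s]]$, and define
$$\pi:\cM\longrightarrow X\otimes k[[s]],\qquad\pi(v)=(\beta\otimes 1)\big(H(s,t)v(s)\bmod t^{n}\big).$$
This map is $A\otimes k[[s]]$-linear. The coefficient of $s^{n-1}$ in $\pi\iota\in\End(X)\otimes k[[s]]$ is $\beta H^{\flat}G^{\flat}\alpha$. By Lemma \ref{l1} it lies in $\rad\End(X)$, as required.

It follows that any product of $2n$ elements of $I=(t)\oplus J$ lies in $\rad E$. So $I$ consists of nilpotent elements. Since $E=k\oplus I$, the algebra $E$ is local with radical $I$. For $n=1$ we have $I=J$. \hfill $\Box$

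\subsection{The translate of the generic fibre}

\begin{df}\label{d4}
A formal family $\cM$ is \emph{tubular} if it is thin, has no constant part, and satisfies $\tau\cM_{K}\simeq\cM_{K}$ over $A_{K}$.
\end{df}

\begin{prop}\label{p4}
The family $\cM$ of Proposition \ref{p1} is tubular.
\end{prop}

\textit{Proof:} The truncations of $\cM$ and $\cM'$ are indecomposable. So both families are thin, by Lemma \ref{l2} and Proposition \ref{p2}, and $\cM$ has no constant part, by Lemma \ref{l1}. Their generic fibres are isomorphic. Hence
$$[\cM'_{1},\cM'_{1}]=[\cM_{1},\cM_{1}]=e,$$
and $[P,\cM'_{1}]=[P,\cM_{1}]$ for every projective module $P$.

Lift a minimal projective presentation of $\cM_{1}$ to a presentation
$$P_{1}\otimes\cO\longrightarrow P_{0}\otimes\cO\longrightarrow\cM\longrightarrow 0,$$
and let $\cN$ be the kernel of $\nu P_{1}\otimes\cO\rightarrow\nu P_{0}\otimes\cO$. The cokernel of this map has special fibre $\nu\cM_{1}$ and generic fibre $\nu\cM_{K}$. These have the same dimension, by (\ref{e3}) and Lemma \ref{l2}. So the cokernel is free over $\cO$, and $\cN$ is a formal family with $\cN_{1}\simeq\tau\cM_{1}\simeq\cM'_{1}$.

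By (A3), for every module $Y$ we have
\begin{equation}\label{e6}
[Y,\cN_{1}]=[\cM_{1},Y]+[P_{1},Y]-[P_{0},Y].
\end{equation}
Put $\gamma=[P_{1},\cM_{1}]-[P_{0},\cM_{1}]$. Taking $Y=\cM_{1}$ gives $[\cM_{1},\cM'_{1}]=e+\gamma$. Taking $Y=\cM'_{1}$ then gives $e=e+2\gamma$, so $\gamma=0$. The analogue of (\ref{e6}) over $K$, with $Y=\cM'_{K}\simeq\cM_{K}$, now yields
$$\dim_{K}\Hom(\cM'_{K},\cN_{K})=e=[\cM'_{1},\cN_{1}].$$
Thus the matrix over $\cO$ whose kernel is $\Hom_{A\otimes\cO}(\cM',\cN)$ has the same rank over $k$ and over $K$. Consequently an isomorphism $\cM'_{1}\simeq\cN_{1}$ lifts to a map $\cM'\rightarrow\cN$, and this map is an isomorphism by Nakayama's lemma.

So $\cM_{K}\simeq\cN_{K}$, which by (A3) is the sum of $\tau\cM_{K}$ and an injective module. That injective module is extended from $k$, and it vanishes by Lemma \ref{l1}. \hfill $\Box$

\section{The algebraization theorem}

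Together with Propositions \ref{p1} and \ref{p4}, the next statement gives Theorem \ref{ti1}. One only has to remove from $C$ the point $x\neq c$ with $\cT_{x}=\cT$, if there is one.

\begin{thm}\label{t1}
Let $\cM$ be a tubular formal family and let $e=[\cM_{1},\cM_{1}]$. Then $\cM$ has a model $(C,c,M)$ with the following properties.
\begin{enumerate}
\item For $x\neq c$, the completion of $M$ at $x$ is thin, and the modules $M/\fm_{x}^{n}M$, $n\geq 1$, are the vertices of a homogeneous tube with mouth $M(x)$.
\item For $x,y\neq c$, the number $[M(x),M(y)]$ is $e$ if $x=y$ and $e-1$ otherwise. In particular these tubes are pairwise distinct.
\end{enumerate}
\end{thm}

We record the consequences announced in the introduction, and then turn to the proof.

\begin{cor}\label{c1}
\begin{enumerate}
\item If $A$ has a stable tube, then it has exactly $|k|$ homogeneous tubes.
\item Suppose that $A$ is symmetric, has a non-zero $\Omega$-periodic module, and has no $\Omega$-periodic simple module. Then there is a family over a smooth curve whose fibres are indecomposable, pairwise non-isomorphic and fixed by $\Omega^{2}$.
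\end{enumerate}
\end{cor}

\textit{Proof:} $(1)$ A curve has $|k|$ points, and $A$ has at most $|k|$ isomorphism classes of modules.

$(2)$ Here $\tau=\Omega^{2}$. Consider a component of the stable Auslander--Reiten quiver which contains a periodic module. All its modules are periodic. The only neighbours of an indecomposable projective module $P$ are $\rad P$ and $P/\operatorname{soc}P$. These are the syzygy and the cosyzygy of a simple module, so they are not periodic. Our component is therefore a full component of the Auslander--Reiten quiver without projective vertices. It is infinite by Auslander's theorem on finite components \cite{ars}, and so it is a stable tube by \cite{hpr}. Now apply Theorem \ref{ti1}. \hfill $\Box$

\subsection{The Zariski closure of a tubular family}

\begin{lem}\label{l3}
Let $\cM$ be tubular. Let $R\subset\cO$ be a finitely generated subalgebra, and let $M$ be a family over $R$ with $M\otimes_{R}\cO\simeq\cM$. After inverting a non-zero element of $R$, there are exact sequences
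$$P_{1}\otimes R\stackrel{f}{\longrightarrow}P_{0}\otimes R\longrightarrow M\longrightarrow 0,\qquad
0\longrightarrow M\longrightarrow\nu P_{1}\otimes R\stackrel{\nu f}{\longrightarrow}\nu P_{0}\otimes R,$$
where the $P_{j}$ are projective and the cokernel of $\nu f$ is free over $R$. For every ideal $I$ of finite codimension in this localization, $M/IM$ is isomorphic to the sum of $\tau(M/IM)$ and an injective module.
\end{lem}

\textit{Proof:} Let $F\subset K$ be the fraction field of $R$. The modules $M_{F}$ and $\tau M_{F}$ become isomorphic over $K$, so they are isomorphic by the Noether--Deuring theorem. This gives the two sequences over $F$, and they spread out to a localization of $R$. They remain exact modulo $I$, so the last assertion follows from (A3). \hfill $\Box$

\begin{prop}\label{p5}
Every tubular formal family $\cM$ has a model.
\end{prop}

\textit{Proof:} Let $V=\Hom_{k}(A,\Mat_{d}(k))$, with the conjugation action of $GL_{d}$. For $z\in V$, let $B(z)\subset V$ be the image of the map $G\mapsto zG-Gz$. The family $\cM$ is an $\cO$-point $\rho(t)$ of $V$. Choose a linear complement $S$ of $B(\rho(0))$ in $V$. The action map $GL_{d}\times(\rho(0)+S)\rightarrow V$ is smooth at $(1,\rho(0))$. After a change of basis of $\cM$, we may therefore assume that $\rho(t)$ is an $\cO$-point of $\rho(0)+S$.

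Let $Z\subset\rho(0)+S$ be its Zariski closure. Thus $k[Z]$ is the subalgebra of $\cO$ generated by the coefficients of $\rho(t)$, and $Z$ carries a tautological family $M$ which induces $\cM$. We will show that $\dim Z\leq 1$.

The maps $k[Z]\rightarrow\cO$ and $k[Z]\otimes k[Z]\rightarrow\Lambda$ are injective. Since $\cM$ is thin, the matrix $D$ has nullity $e-1$ on $Z\times Z$ and nullity $e$ on the diagonal. Let $z$ be a general point of $Z$, and set $N=M(z)$ and $E=\End(N)$. Then:
\begin{itemize}
\item $Z$ is smooth at $z$, and $\dim E=e$;
\item $B(z)+S=V$, because this is an open condition which holds at $\rho(0)$;
\item $N$ is the sum of $\tau N$ and an injective module, by Lemma \ref{l3}.
\end{itemize}
As $\dim B(z)=d^{2}-e=\dim B(\rho(0))$, we have $B(z)\cap S=0$. So the natural linear map
$$T_{z}Z\longrightarrow\Ext^{1}(N,N)$$
is injective.

Let $\eta$ be the image of a tangent vector. Choose a formal arc $z(t)$ in $Z$ with this tangent vector, and let $\cN$ be the corresponding formal family. The extension $\eta$ has middle term $\cN_{2}$. The matrix $D(z,z(t))$ has nullity at least $e-1$ over $\cO$, and nullity $e$ at $t=0$. Its Smith normal form shows that $[N,\cN_{2}]\geq 2e-1$. In the exact sequence
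$$0\longrightarrow E\longrightarrow\Hom(N,\cN_{2})\longrightarrow E\longrightarrow\Ext^{1}(N,N),$$
the last map $g\mapsto\eta g$ thus has rank at most one. If $\eta\neq 0$, this means that $\eta g=\chi(g)\eta$ for an algebra map $\chi:E\rightarrow k$.

By (A4), the right $E$-module $\Ext^{1}(N,N)\simeq\Ext^{1}(N,\tau N)$ embeds in $E^{*}$. A linear form $\lambda$ on $E$ with $\lambda(gg')=\chi(g)\lambda(g')$ for all $g,g'$ is a multiple of $\chi$. There are only finitely many algebra maps $\chi$. So the image of $T_{z}Z$ is a vector space contained in a finite union of lines. Since $k$ is infinite, $\dim Z\leq 1$.

As $\rho'(0)\neq 0$, the algebra $k[Z]$ contains a uniformizer of $\cO$. In particular $Z$ is a curve. Let $R\subset\cO$ be the normalization of $k[Z]$, and let $c$ be the point $R\cap t\cO$ of $C=\Spec R$. The map $\widehat{\cO}_{C,c}\rightarrow\cO$ is a surjection of discrete valuation rings, hence an isomorphism. The pull-back of $M$ to $C$ is a model of $\cM$. \hfill $\Box$

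\subsection{The neighbouring fibres}

\begin{prop}\label{p6}
Let $(C,c,M)$ be any model of a tubular family $\cM$. There is a dense open subset $C^{\circ}\subset C$ with the following properties.
\begin{enumerate}
\item For $x\in C^{\circ}$, the completion $\cN$ of $M$ at $x$ is thin and has no constant part, and the $\cN_{n}$ are the vertices of a homogeneous tube with mouth $\cN_{1}$.
\item For $x,y\in C^{\circ}$, the number $[M(x),M(y)]$ is $e$ if $M(x)\simeq M(y)$ and $e-1$ otherwise.
\end{enumerate}
\end{prop}

\textit{Proof:} $(1)$ The nullity of $D(x,x)$ is $e$ both at $c$ and generically, so it is $e$ near $c$. Where this nullity is constant, the condition that the derivative of $\rho$ at $x$ lies outside the image of $D(x,x)$ is open. It holds at $c$. Together with Remark \ref{r1}, this shows that for general $x$ the completion $\cN$ is thin, with $[\cN_{1},\cN_{1}]=e$, and has no constant part. By Proposition \ref{p3} all the $\cN_{n}$ are indecomposable.

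Reduction and multiplication by $t$ give exact sequences
\begin{equation}\label{e7}
0\longrightarrow\cN_{n}\longrightarrow\cN_{n-1}\oplus\cN_{n+1}\longrightarrow\cN_{n}\longrightarrow 0.
\end{equation}
They do not split, by the Krull--Schmidt theorem, so $\cN_{n}$ is not injective. We take $x$ in the open set given by Lemma \ref{l3}. Then $\cN_{n}\simeq\tau\cN_{n}$ for all $n$.

The endomorphisms of $\cN_{n}$ which factor through the surjection in (\ref{e7}) form a right ideal. By (\ref{e5}) its codimension is
$$2[\cN_{n},\cN_{n}]-[\cN_{n},\cN_{n-1}]-[\cN_{n},\cN_{n+1}]=2n-(n-1)-n=1.$$
So this ideal is the radical, and (\ref{e7}) is almost split by (A5). These sequences account for all irreducible maps to and from the $\cN_{n}$. Hence the $\cN_{n}$ form a component, which is a homogeneous tube.

$(2)$ Suppose that $M(x)\not\simeq M(y)$. The two modules have the same dimension, so $M(x)$ does not belong to the tube of $M(y)$. By (A1), $[M(x),M/\fm_{y}^{n}M]$ is linear in $n$. Using (\ref{e3}), Remark \ref{r1} and (\ref{e5}), we get
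$$[M(x),M(y)]=\lim_{n}\frac{[M(x),M/\fm_{y}^{n}M]}{n}=\lim_{n}\frac{[M(x),M/\fm_{x}^{n}M]}{n}=e-1.$$
\hfill $\Box$

\subsection{Proof of the theorem}

Take a model $(C,c,M)$ given by Proposition \ref{p5}. In view of Proposition \ref{p6}, it is enough to replace it by a model whose general fibres are pairwise non-isomorphic, and then to shrink the curve around $c$. Let $F=k(C)$ and $N=M_{F}$.

We first observe that $\End_{A_{F}}(N)$ is the direct sum of $F$ and a nilpotent ideal. Over $C^{\circ}$ the endomorphisms of $M$ form a vector bundle with fibres $\End(M(x))$. Restrict the kernel of $D$ from $C\times C$ to the diagonal. By Proposition \ref{p3}, its image in this bundle is a subbundle of corank one whose fibres are the radicals. Its generic fibre is the required ideal.

Now let
$$\Gamma=\{(x,y)\in C^{\circ}\times C^{\circ}\ :\ M(x)\simeq M(y)\}.$$
By Proposition \ref{p6} this equivalence relation is the closed subset where $D$ has nullity $e$. Its classes are finite, since for fixed $x$ we have $[M(x),M(y)]=e-1$ for general $y$. Let $L\subset F$ be the field of rational functions which are constant on general classes. For $g\in F$, the symmetric functions of the values of $g$ on the class of $x$ define elements of $L$, after being raised to a power of the characteristic if it is positive. These elements separate general classes. Moreover, in characteristic $p>0$, an element of $F$ whose $p$-th power lies in $L$ is itself in $L$. So $L\subset F$ corresponds to a finite separable morphism of smooth projective curves
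$$q:\overline{C}\longrightarrow\overline{C}_{0}$$
whose general fibres are the classes of $\Gamma$. Let $m$ be its degree.

\medskip

\emph{The module $N$ descends to $L$.} Let $F'$ be a Galois closure of $F/L$. The $m$ embeddings of $F$ in $F'$ over $L$ give $m$ pull-backs of $M$, whose fibres at a general point are isomorphic. The formation of $\Hom$ commutes with passage to a general fibre, so these pull-backs are isomorphic over $F'$. Viewing $N$ as an $A_{L}$-module, we obtain
$$N\otimes_{L}F'\simeq(N\otimes_{F}F')^{m}.$$
Let $E=\End_{A_{L}}(N)$. Radicals commute with separable field extensions, so our first observation gives $(E/\rad E)\otimes_{L}F'\simeq\Mat_{m}(F')$. Thus $E/\rad E$ is a central simple algebra of degree $m$ over $L$. It is split, by Tsen's theorem. Lifting idempotents, we find an $A_{L}$-module $N_{0}$ with $N\simeq N_{0}^{m}$. The Krull--Schmidt theorem gives $N_{0}\otimes_{L}F'\simeq N\otimes_{F}F'$, and the Noether--Deuring theorem gives $N_{0}\otimes_{L}F\simeq N$.

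\medskip

\emph{The morphism $q$ is \'etale at $c$.} Otherwise the divisor $\overline{C}\times_{\overline{C}_{0}}\overline{C}$ is singular at $(c,c)$. It contains the diagonal with multiplicity one, since $q$ is separable, so it has another component through $(c,c)$. Along this component $D$ has nullity at least $e$. But Proposition \ref{p2}, applied to $\cM$, shows that near $(c,c)$ the nullity is $e-1$ away from the diagonal. This is a contradiction.

\medskip

The completion of $L$ at $q(c)$ is therefore $K$, and $N_{0}\otimes_{L}K\simeq\cM_{K}$. The intersection $N_{0}\cap\cM$ is an $A$-stable lattice over the local ring of $\overline{C}_{0}$ at $q(c)$, with completion $\cM$. It extends to a family over an affine neighbourhood of $q(c)$. This is a model of $\cM$ whose fibre at $q(x)$ is $M(x)$ for general $x$. Its general fibres are pairwise non-isomorphic, which completes the proof of Theorem \ref{t1}. \hfill $\Box$

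\subsection{The parameter curve}

\begin{thm}\label{t2}
Let $(C,c,M)$ be as in Theorem \ref{t1}, and let $\operatorname{Jac}$ be the Jacobian of $\overline{C}$. There is an $h\in\End(\operatorname{Jac})$ with $h+h^{\dagger}=1$. The curve $C$ is rational if $e=1$, or if the Rosati involution on $\End(\operatorname{Jac})$ is trivial.
\end{thm}

\textit{Proof:} Remove $c$, and shrink $C=\Spec R$ so that the sequences of Lemma \ref{l3} exist and the $R$-modules $\Hom_{A}(P_{j},M)$ are free. On $C\times C$, let $\Delta$ be the diagonal, let $\sigma$ be the exchange of the factors, and let
$$\mathcal{H}=\Hom_{A\otimes R\otimes R}(\mathrm{pr}_{1}^{*}M,\mathrm{pr}_{2}^{*}M).$$
This is a torsion-free sheaf of rank $e-1$. Apply $\Hom(-,\mathrm{pr}_{2}^{*}M)$ to the presentation of $\mathrm{pr}_{1}^{*}M$. We obtain an exact sequence
$$0\longrightarrow\mathcal{H}\longrightarrow\mathcal{F}_{0}\stackrel{\varphi}{\longrightarrow}\mathcal{F}_{1}\longrightarrow\mathcal{Q}\longrightarrow 0$$
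with $\mathcal{F}_{0}$ and $\mathcal{F}_{1}$ free. Hence $c_{1}(\mathcal{Q})=c_{1}(\mathcal{H})$ in $\operatorname{Pic}(C\times C)$.

By (A3), the transpose of $\varphi$ is obtained by applying $\Hom(\mathrm{pr}_{2}^{*}M,-)$ to $\mathrm{pr}_{1}^{*}(\nu f)$. The second sequence of Lemma \ref{l3} identifies its kernel, which is the dual of $\mathcal{Q}$, with $\sigma^{*}\mathcal{H}$.

The matrix $D$ arises in the same way as $\varphi$, from the projective presentation $A\otimes A\otimes M\rightarrow A\otimes M$ of $M$. So $\mathcal{Q}$ and the cokernel of $D$ agree up to locally free summands. By Theorem \ref{t1} and Proposition \ref{p2}, this cokernel is locally free away from $\Delta$, and its torsion has length one at the generic point of $\Delta$. Therefore $c_{1}(\mathcal{Q})=[\Delta]-\sigma^{*}c_{1}(\mathcal{H})$, that is,
$$[\Delta]=c_{1}(\mathcal{H})+\sigma^{*}c_{1}(\mathcal{H}).$$

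The quotient of $\operatorname{Pic}(C\times C)$ by the classes pulled back from the two factors is the group of divisorial correspondences of $\overline{C}$. This group is $\End(\operatorname{Jac})$. The diagonal corresponds to $1$, and $\sigma^{*}$ to the Rosati involution (see \cite[\S 6]{mi}). So we can take for $h$ the image of $c_{1}(\mathcal{H})$.

If $e=1$, then $\mathcal{H}=0$ and $1=0$ in $\End(\operatorname{Jac})$. If the Rosati involution is trivial, then $2h=1$. In both cases $\operatorname{Jac}=0$. \hfill $\Box$

\end{document}
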